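\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
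\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\Km}{Km}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title[Mordell--Lang in bounded genus]{A Mordell--Lang theorem for the hyperelliptic curves of bounded genus in an abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An abelian variety over $\Qb$ can contain infinitely many symmetric hyperelliptic curves of a given genus. We prove that the points of a finite rank subgroup lying on such curves of bounded genus come, up to homomorphisms and a fixed multiple, from finitely many pointed curves. In particular only finitely many of them are torsion, which was known for genus $2$ curves in simple abelian surfaces. It follows that the rational curves arising from curves of bounded genus never cover the algebraic points of a Kummer surface.
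\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be an abelian variety over $\Qb\subset\C$ and let $C$ be a hyperelliptic curve over $\Qb$ with involution $\iota$. A morphism $f\colon C\to A$ is \textbf{odd} if $f\circ\iota=-f$. For $g\geqslant2$ put
\[
\Hyp_g(A):=\bigcup_{(C,f)}f(C(\Qb)),
\]
where $C$ has genus at most $g$, $f$ is odd, and $f(C)$ is neither a point nor a translate of an elliptic curve. There is no restriction on the degree of $f(C)$.

When $A$ is a surface, the curves $f(C)$ map to rational curves on the Kummer surface $\Km(A)$. This relates $\Hyp_g(A)$ to the following conjecture, made by Bogomolov in 1981 (see \cite{BT,BM}).

\begin{conj}\label{Bog}
Every algebraic point of a K3 surface over a finite field or a number field lies on a rational curve.
\end{conj}

Bogomolov and Tschinkel \cite{BT} proved it for Kummer surfaces over finite fields, using the images of a single hyperelliptic curve. Gazaki and Love \cite{GL} use the points of $\bigcup_g\Hyp_g(A)$ to produce the rational equivalences predicted by Beilinson's conjecture on zero-cycles. In the opposite direction, Baragar and McKinnon \cite{BM} found algebraic points on an elliptic K3 surface lying on no smooth rational curve. The closest result to ours is due to Engel, Krishnamoorthy and Litt \cite{EKL}: if $A$ is a simple abelian surface over an algebraically closed field of characteristic $0$, then $\Hyp_2(A)$ contains only finitely many torsion points.

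We treat every genus, every abelian variety over $\Qb$ and every subgroup of finite rank. The set $\Hyp_g(A)$ is stable under multiplication by non-zero integers, so finiteness can only hold modulo homomorphisms. Hyperelliptic curves are always embedded in their Jacobians by means of a Weierstrass point.

\begin{thm}\label{Main}
Let $A$ be an abelian variety over $\Qb$, let $\Gamma\subset A(\Qb)$ be a subgroup of finite rank and let $g\geqslant2$. There exist an integer $m\geqslant1$, hyperelliptic curves $C_1,\dots,C_l$ of genus at most $g$ and points $y_i\in C_i(\Qb)$ such that
\[
m\cdot\big(\Gamma\cap\Hyp_g(A)\big)\subset\bigcup_{i=1}^l\Hom(\operatorname{Jac}C_i,A)\,y_i .
\]
In particular $\Gamma\cap\Hyp_g(A)$ generates a finitely generated group, and $\Hyp_g(A)$ contains only finitely many torsion points.
\end{thm}

Say that a non-exceptional rational curve on $\Km(A)$ has \textbf{type} $\gamma$ if the curve above it in $A$ has geometric genus $\gamma$.

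\begin{cor}\label{Kummer}
Let $A$ be an abelian surface over a number field $K$ and let $g\geqslant2$.
\begin{enumerate}
\item The $\Qb$-points of $\Km(A)$ lying on no rational curve of type at most $g$ are dense in $\Km(A)(\C)$.
\item If $\End(A_{\Qb})=\Z$, then the points of $A(K)$ whose image lies on such a curve are contained in finitely many subgroups of rank at most $g/2$.
\end{enumerate}
\end{cor}

So, in contrast with finite fields, no construction of bounded genus can prove Conjecture~\ref{Bog} for a Kummer surface over $\Qb$. We do not decide the conjecture itself, and our results are not effective.

Theorem~\ref{Main} is proved by studying the Zariski closure of the relevant points in the universal hyperelliptic curve. A component of this closure is either generically a multisection over its base or a whole family of curves. The two cases lead to different statements.

\subsection{The section case}
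Let $\cB\to Y$ be a principally polarized abelian scheme over an irreducible quasi-projective $\Qb$-variety, and let $\sigma$ be a section.

\begin{defn}
\begin{enumerate}
\item Let $t\in Y(\Qb)$ and $\varphi\in\Hom(\cB_t,A)$. The \textbf{persistence locus} of $\varphi$ is the germ at $t$ of the set of $t'\in Y(\C)$ for which the parallel transport of $\varphi_*\colon H_1(\cB_t,\R)\to H_1(A,\R)$ to $t'$ is $\C$-linear. The pair $(t,\varphi)$ is \textbf{rigid} if this locus is $\{t\}$.
\item A set $\Xi\subset A(\Qb)$ is \textbf{controlled} by $(\cB,\sigma)$ if $m\Xi\subset\bigcup_{i=1}^l\Hom(\cB_{t_i},A)\sigma(t_i)$ for some $m\geqslant1$ and $t_1,\dots,t_l\in Y(\Qb)$.
\item $\cB$ has \textbf{property (U)} if the following holds for every morphism $Z\to Y_\C$ from a smooth connected quasi-projective variety. Any sub-local system of $H^1(\cB_z,\C)_{z\in Z}$ of rank at least $2$ which consists of holomorphic forms has finite monodromy.
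\end{enumerate}
\end{defn}

Families of hyperelliptic Jacobians have property (U) by Lemma~\ref{U}.

\begin{thm}\label{SectionCase}
Assume that $\cB$ has property (U). Then the set of values $\varphi(\sigma(t))$ which lie in $\Gamma$, where $(t,\varphi)$ is rigid, is controlled by $(\cB,\sigma)$.
\end{thm}

When $\varphi$ is an isogeny, this is a problem of Andr\'e--Pink--Zannier type, as studied by Gao \cite{Gao17} and Dill \cite{Dill}. Here $\ker\varphi$ is arbitrary, so the fibers $\cB_t$ may range over infinitely many isogeny classes.

\subsection{The curve case}
For $\gamma\geqslant2$ let $\cH_\gamma$ be the variety of tuples $s=(a_1,\dots,a_{2\gamma+1})$ of distinct numbers with $a_1=0$ and $a_2=1$. Let $C_s$ be the smooth projective curve $\eta^2=\prod_k(\xi-a_k)$, embedded in its Jacobian $J_s$ by the point at infinity.

\begin{thm}\label{CurveCase}
Let $S\subset\cH_\gamma$ be an irreducible subvariety and let $Y\to S$ be the family of the curves $C_s$. Consider the points $(s,y)\in Y(\Qb)$ for which some $\varphi\in\Hom(J_s,A)$ satisfies: $(s,\varphi)$ is rigid on $S$, $\dim\varphi(J_s)\geqslant2$ and $\varphi(y)\in\Gamma$. These points are not Zariski dense in $Y$.
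\end{thm}

Both theorems are proved by the Pila--Zannier method \cite{PZ}, in the form developed by Habegger--Pila \cite{HP16} and Daw--Ren \cite{DR}. It requires two height bounds. The first one, for the base point, compares a height that grows linearly with one that grows logarithmically in the degree of $\varphi$. Comparisons of this kind appear in \cite{HP12} and \cite[\S7.3]{Gao17}; ours takes place on a Grassmann bundle. The second one, for the point $y$, comes from Vojta's method applied to two different curves. For one fixed curve such a bound is due to R\'emond \cite{Rem}.

\subsection*{Structure of the paper}
The geometric tools are collected in \S\ref{SecHyp} and \S\ref{SecWS}, and the two height bounds are proved in \S\ref{SecBase} and \S\ref{SecFiber}. The counting argument of \S\ref{SecCount} is common to both cases. The three theorems are proved in \S\ref{SecEnd}, and Corollary~\ref{Kummer} in \S\ref{SecKummer}.

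\section{Families of hyperelliptic curves}\label{SecHyp}

The first lemma below is Pirola's rigidity theorem \cite{Pir}, and the second is essentially due to Lu--Zuo \cite{LZ}. We recall how both follow from one observation. Let $\cC$ be the total space of a family of hyperelliptic curves over a Riemann surface with local coordinate $s$. If $\Omega_1,\Omega_2$ are holomorphic $1$-forms on $\cC$ with $\iota^*\Omega_i=-\Omega_i$, then
\begin{equation}\label{wedge}
\Omega_1\wedge\Omega_2=0.
\end{equation}
Indeed $(\Omega_1\wedge\Omega_2)/ds$ is an $\iota$-invariant holomorphic form on each fiber.

\begin{lemma}\label{Rigid}
Let $x\in\Hyp_g(A)$. There exist $\gamma\leqslant g$, a pair $(s,\varphi)$ which is rigid on $\cH_\gamma$ and $y\in C_s(\Qb)$ such that $\dim\varphi(J_s)\geqslant2$ and $2x=2\varphi(y)$.
\end{lemma}
\begin{proof}
Let $x\in f(C)$. The normalization of $f(C)$ has genus $\gamma\in[2,g]$, and its quotient by $-1$ is rational. So we may assume that $C=C_s$ and that $f$ is birational onto its image. Then $f=f(\infty)+\varphi$ with $2f(\infty)=0$ and $\dim\varphi(J_s)\geqslant2$.

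Suppose that $\varphi$ persists along a holomorphic disc through $s$. We get an odd map $\cC\to A$, which has rank at most $1$ by \eqref{wedge}. So all fibers have the same image, and they dominate $C_s$. Since they have the same genus $\gamma\geqslant2$, they are isomorphic to $C_s$. The moduli map of $\cH_\gamma$ has finite fibers, so the disc is constant.
\end{proof}

\begin{lemma}\label{U}
The Jacobian scheme over $\cH_\gamma$ has property (U). Property (U) passes to pull-backs and isogeny factors, and it descends along surjective morphisms.
\end{lemma}
\begin{proof}
By the Lefschetz theorem we may assume that $Z$ is a curve. Work on its universal cover. Let $\Lambda\subset H^1(C_z,\Q)$ be the sum of all constant sub-Hodge structures. Monodromy preserves a lattice and a positive definite form on $\Lambda$, so it acts on $\Lambda$ through a finite group. Hence it suffices to show that $\omega_1\in\Lambda_\C$ whenever $\omega_1,\omega_2$ are independent holomorphic forms with constant periods.

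Put $z_i=\int_\infty\omega_i$. By \eqref{wedge} we have $dz_1\wedge dz_2=0$, so $z_1=F(z_2)$ near a general point. The functions $u=\omega_1/\omega_2=F'(z_2)$ and $v=du/\omega_2=F''(z_2)$ therefore map all nearby fibers onto one plane curve, with smooth projective model $C^\natural$. The form $\omega_1=u\,du/v$ is pulled back from $C^\natural$. One homomorphism $H^1(C^\natural,\Z)\to H^1(C_z,\Z)$ occurs for uncountably many $z$, so it is a morphism of Hodge structures for all $z$. Thus $\omega_1\in\Lambda_\C$.

The remaining assertions hold because a dominant base change replaces the monodromy group by a subgroup of finite index.
\end{proof}

\section{Weakly special subvarieties}\label{SecWS}

Let $\pi\colon\fA_b\to\cA_b$ be the universal principally polarized abelian variety of dimension $b$ with level-$4$-structure. Put $V=\Q^{2b}$ and let $u\colon\cX=V_\R\times\HH_b\to\fA_b$ be the uniformization. A point $\tau$ of the Siegel space $\HH_b$ defines a complex structure on $V_\R$ and a Lagrangian $F_\tau\subset V_\C$. The map $(v,\tau)\mapsto(v\bmod F_\tau,F_\tau)$ embeds $\cX$ as an open subset of an algebraic vector bundle $\cX^\vee$ over the Lagrangian Grassmannian. There is a fundamental set $\cF$, the product of a box with finitely many translates of a Siegel set, on which $u$ is definable in $\R_{\mathrm{an},\exp}$ \cite{PS}.

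A \textbf{weakly special} subset of $\cX$ is an orbit $N(\R)^+p$. Here $(Q,\cY)$ is a connected mixed Shimura subdatum, $p=(v,\tau)\in\cY$, and $N$ is a connected normal subgroup of $Q$ with semisimple reductive part. We use the description in \cite[\S3.2]{Gao17}. There are a pure subdatum $(G,X_G)$, a semisimple normal subgroup $G_N$ of $G$, $G$-stable subspaces $V_N\subset V_Q\subset V$ and $v_0\in V$ such that $G_N$ acts trivially on $V_Q/V_N$ and
\begin{equation}\label{WS}
\cY=(v_0+V_{Q,\R})\times X_G,\qquad N(\R)^+p=(v+V_{N,\R})\times X_N,\qquad X_N:=G_N(\R)^+\tau .
\end{equation}
Let $V'$ be the orthogonal complement of $V^{G_N}$ for the polarization. It is the sum of the non-trivial irreducible $G_N$-submodules of $V$.

Let $Z\subset\fA_{b,\C}$ be an irreducible subvariety and $\wt Z$ an irreducible analytic component of $u^{-1}(Z)$. Write $\langle\wt Z\rangle$ for the smallest weakly special subset containing $\wt Z$, and put $\delta(Z)=\dim\langle\wt Z\rangle-\dim Z$. If $\langle\wt Z\rangle=N(\R)^+p$, then $G_N$ is the connected algebraic monodromy group of $V$ on the smooth locus of $Z$. Indeed both groups have the orbit $X_N$ by \cite[3.6, 3.7]{Moo}, and neither has a $\Q$-factor of compact type. A subvariety $Z$ of $\ov Y\subset\fA_b$ is \textbf{weakly optimal} in $\ov Y$ if $\delta(Z')>\delta(Z)$ for all irreducible $Z'$ with $Z\subsetneq Z'\subset\ov Y$.

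\begin{thm}[Gao \cite{Gao20}]\label{AS}
\begin{enumerate}
\item Let $W\subset\cX^\vee$ be an algebraic subvariety. Let $\mathcal Z$ be an irreducible analytic subset of $\operatorname{graph}(u)\cap(W\times Z)$ with Zariski dense image in $Z$. Then $\dim W-\dim\mathcal Z\geqslant\delta(Z)$.
\item For each irreducible $\ov Y\subset\fA_b$ there is a finite list of triples $(Q,\cY,N)$ with the following property. If $Z$ is weakly optimal in $\ov Y$, then $u(\langle\wt Z\rangle)=u(N(\R)^+p)$ for a triple in the list and some $p\in\cY$.
\end{enumerate}
\end{thm}

\section{Diophantine estimate for the base}\label{SecBase}

\subsection{Preliminary}
Enlarging $\Gamma$, we assume that
\[
\Gamma=\{x\in A(\Qb)\mid nx\in\Hom(A^r,A)\,c\text{ for some }n\geqslant1\}
\]
for a point $c\in A^r(\Qb)$. Let $K$ be a number field over which $A$, $\End(A)$, $c$ and the family under consideration are defined. Then $\Gamma$ is stable under $\End(A)$ and $\operatorname{Gal}(\Qb/K)$.

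Let $\kappa=(\kappa_j)_j\colon A\to\PP^{n_0}$ be induced by an embedding of $A/\pm1$. Put $L=\kappa^*\cO(1)$, with N\'eron--Tate height $\hh$. The polarizations define the adjoint $\varphi^\dagger$ and the Rosati norm $\|\varphi\|$ of a homomorphism. For $t\in Y(\Qb)$ let $h(t)$ be the Weil height in a fixed projective embedding, and put
\[
D(t)=\max(2,[K(t):K]),\qquad\Delta(t)=D(t)\max(1,h(t)).
\]
Implied constants depend only on the fixed data. We use the following known facts.
\begin{itemize}
\item[(F1)] The Faltings height of $\cB_t$ and the N\'eron--Tate height of $\sigma(t)$ are $\ll1+h(t)$ (\cite[Chapter V]{FC}, \cite[Theorem A.1]{DGH}).
\item[(F2)] $\Hom(\cB_t,A)$ has a basis of norms at most $\Delta(t)^{O(1)}$, defined over an extension of $K(t)$ of bounded degree. This is the endomorphism estimate \cite{MW94,GR} for $\cB_t\times A$, combined with Minkowski's second theorem.
\item[(F3)] Take boundedly many points of $A$, of height at most $T$ and defined over one field of degree at most $T$, where $T\geqslant2$. Their group of $\Z$-linear relations has a basis of norms at most $T^{O(1)}$ \cite{Ma84,Ma88}.
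\item[(F4)] A period matrix in a fixed Siegel set of any conjugate of $\cB_t$ has entries of absolute value at most $\Delta(t)^{O(1)}$ (the matrix lemma, \cite{MW93}).
\end{itemize}

\subsection{Height of a rigid pair}

\begin{prop}\label{BaseHeight}
If $(t,\varphi)$ is rigid on $Y$, then $h(t)\ll\log D(t)$.
\end{prop}
\begin{proof}
The basis in (F2) defines a homomorphism $\cB_t\to A^k$, with $k$ bounded, which is also rigid. So it suffices to prove, for every $A$ and every rigid pair, that
\begin{equation}\label{logbound}
h(t)\ll\log(2+\|\varphi\|).
\end{equation}
We may fix $e=\dim\varphi(\cB_t)$. The subspace $\varphi^\dagger(\Lie A)\subset\Lie\cB_t$ is a point $p$ of the Grassmann bundle of $e$-planes in $\Lie\cB$. By Noetherian induction, it is enough to take an irreducible subvariety $P$ of this bundle in which such points are dense, and to prove \eqref{logbound} on a dense open subset of $P$. We may assume that $P$ is smooth of positive dimension. Let $\cS\subset\Lie\cB$ be the tautological subbundle on $P$, and give $\cL=\det\cS^\vee$ the Hodge metric.

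\smallskip
\emph{Step 1: the curvature of $\cL$ is semipositive, and positive at some point.}
Let $F^1\subset H^1$ be the Hodge bundle, $\cK\subset F^1$ the annihilator of $\cS$, and $W$ the orthogonal complement of $\cK$ in $F^1$. Then $\cL=\det F^1\otimes\det\cK^\vee$. The flat hermitian form on $H^1$ is positive on $F^1$ and negative on its complement $\ov{F^1}$. Apply the curvature formula for subbundles to $F^1$ and to $\cK$. On a tangent vector $\zeta$ of type $(1,0)$, the curvature of $\cL$ is a positive multiple of
\[
\big\|\mathrm{pr}_{\ov{F^1}}\nabla_\zeta|_W\big\|^2+\big\|\mathrm{pr}_W\nabla_\zeta|_{\cK}\big\|^2 .
\]
Suppose that this vanishes, and let $w$ be a smooth section of $W$. Then $\nabla_\zeta w$ and $\nabla_{\bar\zeta}w$ lie in $F^1$. Differentiating $\langle w,k\rangle=0$ for holomorphic sections $k$ of $\cK$ shows that they lie in $W$. So the curvature is positive wherever the real analytic map $p'\mapsto W_{p'}$, taken in a flat trivialization, is an immersion.

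Let $p\in P$ come from a rigid pair $(t,\varphi)$. Then $W_p=\varphi^*H^0(A,\Omega^1)$, and the persistence locus is $\{t'\mid W_p\subset F^1_{t'}\}$. Consider the complex analytic set $\{(t',W')\mid W'\subset F^1_{t'}\}$ and its projection to $W'$. The point $(t,W_p)$ is isolated in its fiber, so the fibers are discrete near this point. The map $p'\mapsto(t',W_{p'})$ is injective. Hence $p'\mapsto W_{p'}$ has discrete fibers near $p$, and it is an immersion somewhere by the constant rank theorem.

\smallskip
\emph{Step 2: bigness.}
By Gabber's lemma \cite{De}, after shrinking $P$ and passing to a finite cover, there is a projective model over $\cO_K$ on which $\cB$ extends to a semi-abelian scheme. After blowing up, $\cS$ extends to a subbundle of its Lie algebra, and the generic fiber $\ov P$ is smooth with normal crossings boundary. The Hodge metric on this Lie algebra has logarithmic singularities \cite{Mum,FC}. So a local generator $\varepsilon$ of $\det\cS$ satisfies
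\begin{equation}\label{loglog}
\big|\log\|\varepsilon\|\big|\ll\log(2+\lambda),
\end{equation}
where $\lambda\geqslant0$ is an archimedean local height for the boundary.

The function $\log\|\varepsilon\|$ is plurisubharmonic by Step 1, and by \eqref{loglog} it extends plurisubharmonically across the boundary. So $c_1(\cL)$ contains a positive current which is smooth and strictly positive on a non-empty open set. Such a line bundle is big \cite[Theorem 1.2]{Bou}. Let $h_{\ov P}\geqslant1$ be an ample height. On a dense open set we get $h_{\ov P}\ll h_\cL+O(1)$.

\smallskip
\emph{Step 3: upper bound for $h_\cL(p)$.}
Fix a basis of $\Lie A$ which is integral for the N\'eron model. The images under $\varphi^\dagger$ of $e$ suitable basis vectors have a non-zero wedge product in $\det\cS_p$. It is integral by the N\'eron mapping property, and its Hodge norm is $\ll\|\varphi\|^e$ at each archimedean place. We pass to a smooth metric using \eqref{loglog} and the concavity of the logarithm. This gives
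\[
h_\cL(p)\ll\log(2+\|\varphi\|)+\log(2+h_{\ov P}(p)).
\]
Since $h(t)\ll h_{\ov P}(p)$, Step 2 yields \eqref{logbound}.
\end{proof}

\section{Diophantine estimate for the fiber}\label{SecFiber}

The result of this section does not need rigidity.

\begin{prop}\label{FiberHeight}
Let $s\in\cH_\gamma(\Qb)$, $y\in C_s(\Qb)$ and $\varphi\in\Hom(J_s,A)$. If $\dim\varphi(J_s)\geqslant2$ and $\varphi(y)\in\Gamma$, then $h(\xi(y))\leqslant\Delta(s)^{O(1)}$.
\end{prop}

We follow Bombieri's version of Vojta's method \cite[Chapter 11]{BG}. As in \cite{Yu25}, arithmetic bigness replaces Siegel's lemma. Sums over places $v$ carry the usual weights $n_v$, and arithmetic intersection numbers are divided by the degree of the ground field.

\subsection{Comparison of metrics}
Let $\ov L$ be $L$ with its canonical adelic metric, and give $\cO(1)$ the max metric. The restriction $f$ of $\varphi$ to $C_s$ is odd. So $\kappa\circ f=R_\varphi\circ\xi$ for a morphism $R_\varphi\colon\PP^1\to\PP^{n_0}$. Its degree $d(\varphi)=\frac12\deg f^*L$ is a fixed multiple of $\|\varphi\|^2$.

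\begin{lemma}\label{Compare}
There is a constant $c_0\geqslant1$ with the following property. Under a suitable isomorphism $f^*L\simeq\xi^*\cO(d(\varphi))$, the logarithmic ratios $g_v$ of the two metrics satisfy $\sum_vn_v\sup|g_v|\leqslant d(\varphi)\Delta(s)^{c_0}$. In particular
\[
\big|\hh(\varphi(y))-d(\varphi)h(\xi(y))\big|\leqslant d(\varphi)\Delta(s)^{c_0}\qquad\text{for all }y\in C_s(\Qb).
\]
\end{lemma}
\begin{proof}
Write $\Delta=\Delta(s)$, and assume first that $d=d(\varphi)\leqslant\Delta^{O(1)}$. By (F1) for the tautological section over the universal curve, the points $R_\varphi(0),\dots,R_\varphi(2d)$ have height at most $\Delta^{O(1)}$. A vector of polynomials of degree at most $d$ which is proportional to $R_\varphi$ at these $2d+1$ points is a constant multiple of $R_\varphi$. By Cramer's rule, $R_\varphi$ has height at most $\Delta^{O(1)}$. The usual resultant estimate now gives $\sum_vn_v\sup|g_v|\leqslant\Delta^{O(1)}$.

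In general write $\varphi=\sum m_i\varphi_i$ in the basis of (F2). By the theorem of the cube, $f^*\ov L$ is isometric to a linear combination of the $f_i^*\ov L$ and $(f_i+f_j)^*\ov L$, with coefficients $\ll\max m_i^2$. The form $d$ is integer valued and positive definite, of bounded rank, with coefficients at most $\Delta^{O(1)}$. So $\max m_i^2\leqslant d(\varphi)\Delta^{O(1)}$, and the first case applies.
\end{proof}

\subsection{Proof of Proposition~\ref{FiberHeight}}
Suppose that there are triples $(s_n,y_n,\varphi_n)$ as in the statement with $h_n:=h(\xi(y_n))\geqslant\Delta(s_n)^n$. Put $x_n=\varphi_n(y_n)$ and $d_n=d(\varphi_n)$.

\smallskip
\emph{Step 1: choice of two triples.}
Let $(z_a)$ be coordinates on $\Lie A$, orthonormal for $L$. Let $\Theta_n$ be the hermitian matrix with entries $\frac{\sqrt{-1}}{2}\int_{C_{s_n}}f_n^*(dz_a\wedge d\bar z_b)$. It has trace $2d_n$ and rank at least $2$. Up to a fixed scalar it represents $q=\varphi_n\varphi_n^\dagger\in\End(A)$.

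We may replace $\varphi_n$ by $\alpha\varphi_n$ for an isogeny $\alpha$ of $A$, which replaces $q$ by $\alpha q\alpha^\dagger$. Take for $\alpha$ an integral multiple of a close rational approximation to $(q+\epsilon')^{-1/2}\in\End(A)\otimes\R$, with $\epsilon'>0$ small. Then the non-zero eigenvalues of $\Theta_n$ are almost equal. So we may assume that
\begin{equation}\label{eigen}
\text{every eigenvalue of $\Theta_n$ is at most }\tfrac23\tr\Theta_n .
\end{equation}

By Lemma~\ref{Compare} we have $\hh(x_n)/(d_nh_n)\to1$. Passing to a subsequence, the directions of the $x_n$ converge in the Euclidean space $\Gamma\otimes\R$. Let $\theta>0$ be small. Take one late term of the sequence and one much later term, and rename them $1$ and $2$. After multiplying $\varphi_1$ and $\varphi_2$ by suitable positive integers, and setting $H=d_1h_1$, we have
\begin{equation}\label{choice}
|d_2h_2-H|\leqslant\theta H,\quad\hh(x_1-x_2)\leqslant\theta H,\quad d_2\leqslant\theta d_1,\quad E:=\sum_{i=1}^2d_i\Delta(s_i)^{c_0}\leqslant\theta H .
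\end{equation}
From now on, implied constants depend only on $A$, $L$ and $\gamma$.

\smallskip
\emph{Step 2: a small section.}
On $C_{s_1}\times C_{s_2}$ consider the nef adelic line bundles
\[
\ov\cM_\pm=(f_1\pm f_2)^*\ov L,\qquad\ov\cN=f_1^*\ov L+f_2^*\ov L,\qquad\text{so that }\ov\cM_++\ov\cM_-=2\ov\cN.
\]
We have $\cM_-\cdot\cN=\cN^2=8d_1d_2$. Integrating the square of the curvature form and using \eqref{eigen}, we get
\[
\cM_-^2=2\big(\tr\Theta_1\tr\Theta_2-\tr(\Theta_1\Theta_2)\big)\geqslant\cN^2/3 .
\]
Apply Lemma~\ref{Compare} at the points where $\xi$ is a root of unity. It shows that the essential minimum of $f_i^*\ov L$ is at most $d_i\Delta(s_i)^{c_0}$. Zhang's inequality \cite{Zh} gives $(f_i^*\ov L)^2\leqslant4d_i^2\Delta(s_i)^{c_0}$. Hence $\ov\cN^3\leqslant3E\cN^2$. By nefness, $\ov\cM_-^2\cdot\ov\cN\leqslant4\ov\cN^3$.

Let $\ov\cM$ be $\ov\cM_-$ with its archimedean metrics multiplied by $e^{-7E}$, and put $\epsilon=1/12$. Then
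\[
\ov\cM^3-3\epsilon\,\ov\cM^2\cdot\ov\cN\geqslant21E\cM_-^2-\ov\cN^3-\tfrac72E\cN^2\geqslant\tfrac12E\cN^2>0 .
\]
By Yuan's theorem (\cite[Theorem 2.2]{Yu08}, \cite[\S5.2]{YZ}), the left side is a lower bound for the arithmetic volume of $\ov\cM-\epsilon\ov\cN$. So for some $k$ divisible by $12$ there is a non-zero section $\Sigma$ of $k(\cM_--\epsilon\cN)$ with $\sum_vn_v\log\sup\|\Sigma\|_v\leqslant7kE$.

Put $r_i=k(2-\epsilon)d_i$ and $P_j=\Sigma\cdot\big((f_1+f_2)^*\kappa_j\big)^k$. By Lemma~\ref{Compare}, the $P_j$ are sections of the pull-back of $\cO(r_1,r_2)$ from $\PP^1\times\PP^1$, and for the max metric
\begin{equation}\label{supP}
\sum_vn_v\log\max_j\sup\|P_j\|_v\leqslant O(kE).
\end{equation}

\smallskip
\emph{Step 3: the index is large.}
Put $\xi_i=\xi(y_i)$. It is not a branch point, as its height is too large. So $\xi-\xi_i$ is a local parameter at $y_i$. Among the non-zero Taylor coefficients of $\Sigma$ at $(y_1,y_2)$, choose one whose order $(i_1,i_2)$ minimizes $\nu=i_1/r_1+i_2/r_2$. The coefficients of order $(i_1,i_2)$ of the $P_j$ then form a non-zero multiple of the vector $(\kappa_j(x_1+x_2)^k)_j$.

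The covering $\xi$ splits over the open $v$-adic disc with center $\xi_i$ and radius
\[
\varrho_{i,v}=c_v\prod_l\min(1,|\xi_i-a_l(s_i)|_v),
\]
where $c_v=|4|_v$ for finite $v$ and $c_v=1/2$ otherwise. We have $\sum_vn_v\log\varrho_{i,v}^{-1}\ll h_i$. Cauchy's inequalities at all places and \eqref{supP} give
\[
k\,h(\kappa(x_1+x_2))\leqslant r_1h_1+r_2h_2+O(i_1h_1+i_2h_2)+O(kE).
\]
By the parallelogram law, Lemma~\ref{Compare} and \eqref{choice}, the left side is at least $4kH-O(\theta kH)$. The right side is at most $(4-2\epsilon)kH+O((\nu+\theta)kH)$. Therefore $\nu\gg1$ when $\theta$ is small.

\smallskip
\emph{Step 4: the index is small.}
The norm to $\PP^1\times\PP^1$ of a non-zero $P_j$ is a non-zero polynomial $P$ of partial degrees at most $e_i:=4r_i$. By \eqref{supP} we have $h(P)\ll kE$. Its index at $(\xi_1,\xi_2)$ with respect to $(e_1,e_2)$ is at least $\nu/4$. Roth's lemma \cite[Lemma 6.3.7]{BG} bounds this index by $4\sqrt\vartheta$, provided that
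\[
\vartheta\leqslant1/2,\qquad e_2/e_1\leqslant\vartheta,\qquad\min_ie_ih_i\geqslant\vartheta^{-1}(h(P)+8e_1).
\]
By \eqref{choice} these conditions hold with some $\vartheta\ll\theta$. So $\nu\ll\sqrt\theta$, which contradicts Step 3 for small $\theta$. \qed

\section{Counting Galois conjugates}\label{SecCount}

In the section case, call $(t,\varphi)$ \textbf{marked} if it is rigid and $\varphi(\sigma(t))\in\Gamma$. In the curve case, let $\cB\to Y$ be the pull-back of the Jacobian scheme and $\sigma(s,y)=y$. Call $(t,\varphi)$, with $t=(s,y)$, \textbf{marked} if it satisfies the three conditions of Theorem~\ref{CurveCase}. In both cases $b$ denotes the relative dimension of $\cB$.

Rigidity means that the pair is an isolated point of the scheme of homomorphisms to $A$. So the set of marked pairs is stable under $\operatorname{Gal}(\Qb/K)$.

\subsection{Galois orbit}

\begin{prop}\label{Complexity}
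There is an integer $k$ with the following property. If $(t,\varphi)$ is marked, then $h(t)\leqslant D(t)^{O(1)}$. Moreover there exist $\Phi\colon\cB_t\to A^k$ and $\Psi\colon A^r\to A^k$, of norms at most $D(t)^{O(1)}$, such that $\Phi(\sigma(t))=\Psi(c)$ and $\varphi$ is a $\Q$-linear combination of the components of $\Phi$.
\end{prop}
\begin{proof}
The height bound follows from Proposition~\ref{BaseHeight}, together with Proposition~\ref{FiberHeight} in the curve case. By (F1), (F2) and (F3), the group
\[
\{(\psi,\chi)\in\Hom(\cB_t,A)\times\Hom(A^r,A)\mid\psi(\sigma(t))=\chi(c)\}
\]
has a basis of norms at most $D(t)^{O(1)}$. Its rank is bounded, and it contains a pair $(n\varphi,\chi)$ with $n\geqslant1$. Take this basis, completed by zeros, as the components of $(\Phi,\Psi)$.
\end{proof}

\subsection{Normalization}\label{Normal}
Assume that marked pairs exist. Then the moduli map of $Y$ (section case) or of $S$ (curve case) is generically finite, since a persistence locus contains the germ of a fiber of this map. After a finite \'etale base change giving a level structure, $t\mapsto(\cB_t,\sigma(t))$ is a generically finite map $Y\to\fA_b$. We replace $Y$ by a small dense open subset of the image. This preserves property (U) and Proposition~\ref{Complexity}, and we obtain the following situation.
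\begin{itemize}
\item $Y\subset\fA_b$ and $\pi(Y)$ are smooth and locally closed, and $\pi|_Y$ is smooth onto $\pi(Y)$.
\item In the section case $\pi|_Y$ is \'etale. In the curve case its fibers are curves, and the tangent lines of any germ of such a curve span the Lie algebra of the abelian variety containing it.
\item If $(t,\varphi)$ is marked, then $(\pi(t),\varphi)$ is rigid on $\pi(Y)$.
\end{itemize}
Fix the list given by Theorem~\ref{AS}(2) for the closure $\ov Y$. The Shimura variety $M_Q$ of a subdatum $(Q,\cY)$ is finite over $\fA_b$. We shrink $Y$ so that each $(Y\times_{\fA_b}M_Q)_{\mathrm{red}}$ is finite \'etale over $Y$, possibly empty. Then
\begin{equation}\label{germ}
\text{for }p\in\cY\cap u^{-1}(Y),\text{ the germ of $u^{-1}(Y)$ at $p$ lies in }\cY .
\end{equation}
We enlarge $K$ whenever necessary, so that $Y$ remains defined over $K$.

\subsection{Application of Pila--Wilkie}
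For a marked pair $(t,\varphi)$ and $p=(v,\tau)\in u^{-1}(t)$, regard $\varphi_*$ as a map on $V_\R$. Let $T_\varphi\subset\HH_b$ be the locus where it is $\C$-linear.

\begin{prop}\label{Count}
Let $(t,\varphi)$ be marked, with $D(t)$ large enough. After replacing $(t,\varphi)$ by a conjugate over $K$, there exist a subvariety $Z\subset\ov Y$, a point $p=(v,\tau)\in\wt Z$ above $t$ and a triple $(Q,\cY,N)$ in the list such that $p\in\cY$, $\langle\wt Z\rangle=N(\R)^+p$ and
\[
\varphi_*(V_N)=0,\qquad\codim_\tau(T_\varphi\cap X_N,X_N)=\dim Z>0 .
\]
\end{prop}
\begin{proof}
For $\mu=(M,w)\in\Hom_\C(V_\C,\Lie A^k)\times\Lie A^k$ put
\[
\cX_\mu=\{(v,\tau)\in\cX\mid M(F_\tau)=0,\ Mv=w\}.
\]
These equations are complex algebraic in $\mu$ and in the point of $\cX^\vee$.

Fix a logarithm $\wt c$ of $c$. Lift each conjugate of $t$ to $\cF$, and consider the corresponding conjugate of $(\Phi,\Psi)$. The lift lies in $\cX_\mu$ with $\mu=(\Phi_*,\Psi_*\wt c+\lambda)$ for some period $\lambda$ of $A^k$. By Proposition~\ref{Complexity} and (F4), the integral vector $(\Phi_*,\Psi_*,\lambda)$ has height at most $D(t)^{O(1)}$. The parameter $\mu$ is its image under a fixed $\R$-linear map.

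We use the Pila--Wilkie theorem in the form of \cite[Corollary 7.2]{HP16} and \cite[Theorem 9.1]{DR}. It concerns a set of pairs definable in $\R_{\mathrm{an},\exp}$. Suppose that we are given pairs in this set whose first coordinates are rational of height at most $T$, and whose second coordinates take more than $c(\epsilon)T^\epsilon$ values. Then the set contains a continuous path which starts at one of the given pairs and is real analytic on $(0,1)$, with semi-algebraic first coordinate and non-constant second coordinate.

For large $D(t)$ we thus get a path $(\mu(x),p(x))$ with $p(x)\in\cX_{\mu(x)}\cap u^{-1}(Y)$. Here $p(x)$ is non-constant, and $\mu(x)$ lies in a complex algebraic variety $\mathcal T$ of dimension at most $1$. After conjugation, the initial point $(\mu,p)$ corresponds to $(t,\Phi,\Psi)$.

Let $Z$ be the Zariski closure of the arc $u(p(x))$. It is irreducible of positive dimension. Let $\wt Z$ be a component of its preimage containing the arc. Let $I$ be an irreducible component, containing the path, of
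\[
\{(\mu',p')\in\mathcal T\times\langle\wt Z\rangle\mid p'\in\cX_{\mu'}\},
\]
and let $W\subset\cX^\vee$ be the Zariski closure of its projection. This set is algebraic, so
\[
\dim W\leqslant\dim I\leqslant1+\dim_p(\cX_\mu\cap\langle\wt Z\rangle).
\]
Apply Theorem~\ref{AS}(1) to a component of $\operatorname{graph}(u)\cap(W\times Z)$ containing the arc. We obtain
\begin{equation}\label{defect}
\delta(Z)\leqslant\dim_p(\cX_\mu\cap\langle\wt Z\rangle).
\end{equation}
This inequality is preserved if we enlarge $Z$ and $\wt Z$ without increasing $\delta$. So we may assume that $Z$ is weakly optimal. After a deck transformation we have $\langle\wt Z\rangle=N(\R)^+p$ for a triple in the list.

Put $2\rho=\dim_\Q\varphi_*(V_N)$. Since $\varphi$ is a combination of the components of $\Phi$, \eqref{WS} gives
\[
\cX_\mu\cap\langle\wt Z\rangle\subset\big(v+(V_N\cap\ker\varphi_*)_\R\big)\times(T_\varphi\cap X_N).
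\]
So \eqref{defect} implies
\[
\rho+\codim_\tau(T_\varphi\cap X_N,X_N)\leqslant\dim Z .
\]
The manifold $X_N$ contains a branch through $\tau$ of the closure of $\pi(Z)$. By rigidity, $\tau$ is isolated in the intersection of this branch with $T_\varphi$. Hence the codimension is at least $\dim\pi(Z)$, and $\rho\leqslant\dim Z-\dim\pi(Z)$.

Suppose that $\dim Z>\dim\pi(Z)$. Then we are in the curve case, the difference is $1$, and $\wt Z$ contains the lift of a germ of a fiber of $\pi|_Y$. This forces $V_N=V$, so $\rho=\dim\varphi(\cB_t)\geqslant2$, a contradiction. Therefore $\dim Z=\dim\pi(Z)$, and the proposition follows.
\end{proof}

\section{End of the proof}\label{SecEnd}

By Proposition~\ref{Complexity} and Northcott's theorem, the marked pairs with $D(t)$ bounded involve only finitely many points $t$.

\begin{proof}[Proof of Theorem~\ref{CurveCase}]
Normalize $Y$ as in \S\ref{Normal}. It suffices to show that the conclusion of Proposition~\ref{Count} cannot hold. By \eqref{germ}, $\cY$ contains the lift of a germ of a fiber of $\pi|_Y$, so $V_Q=V$. Thus $G_N$ acts trivially on $V/V_N$. Since $\varphi_*(V_N)=0$, the map $\varphi_*$ is $G_N$-invariant. Hence $X_N\subset T_\varphi$, whereas the codimension in Proposition~\ref{Count} is positive.
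\end{proof}

\begin{proof}[Proof of Theorem~\ref{SectionCase}]
We use induction on $b$, the case $b=0$ being trivial. By Noetherian induction it suffices to control the values of the marked pairs over a dense open subset of $Y$. So we may normalize $Y$ as in \S\ref{Normal}.

\smallskip
\emph{Step 1: finitely many smaller families.}
Take a triple $(Q,\cY,N)$ in the list with $V'\neq0$, and a component $Y_1$ of $(Y\times_{\fA_b}M_Q)_{\mathrm{red}}$. Let $e$ be the orthogonal projector of $V$ onto $V_N+V'$. It commutes with $G$, so it is a rational endomorphism of $\cB$ over $Y_1$. The orthogonal complement of $V_N$ in $V_Q$ is fixed by $G_N$, hence orthogonal to $V'$. So $e(V_Q)=V_N$.

After replacing $Y_1$ by a finite \'etale cover, there is a surjection $q\colon\cB\to\cB^\flat$ whose kernel has rational homology $V_N+V'$, where $\cB^\flat$ is principally polarized with level structure. Its relative dimension $b^\flat$ is less than $b$. Choose $m\geqslant1$ and $i\colon\cB^\flat\to\cB$ such that $i\circ q=m(1-e)$ and $mev_0$ is a lattice vector.

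Let $Y^\flat\subset\fA_{b^\flat}$ be the image of $Y_1$ under the classifying map of $(\cB^\flat,q\sigma)$. Shrink $Y$ so that all the maps $Y_1\to Y^\flat$ are smooth with locally closed image. By Lemma~\ref{U} and the induction hypothesis, the theorem holds for each $Y^\flat$. A set controlled by the family over $Y^\flat$ is controlled by $(\cB,\sigma)$. So is the union of its conjugates over $K$.

Now let $(t,\varphi)$, $p$, $Z$ and $(Q,\cY,N)$ be as in the conclusion of Proposition~\ref{Count}. We have $V'\neq0$ because $\dim X_N>0$. The point $p$ gives a point of some $Y_1$ above $t$; let $t^\flat$ be its image in $Y^\flat$. Put $\varphi^\flat=\varphi\circ i$. The vector $mev$ lies in $V_{N,\R}$ modulo the lattice, and $\varphi_*(V_N)=0$. Therefore
\[
m\,\varphi(\sigma(t))=\varphi^\flat(q\sigma(t)).
\]
It remains to prove that $(t^\flat,\varphi^\flat)$ is rigid on $Y^\flat$.

\smallskip
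\emph{Step 2: the Hodge structure on $V'$.}
Let $G_\perp$ be the normal subgroup of $G^{\mathrm{der}}$ complementary to $G_N$, so that $X_G=X_N\times X_\perp$. We claim that the complex structure on $V'_\R$ does not depend on the coordinate in $X_\perp$.

Let $J$ be the complex structure at $\tau$. Let $\fp_N$ and $\fp_\perp$ be the non-compact parts of the Cartan decompositions at $\tau$ of $\Lie G_{N,\R}$ and $\Lie G_{\perp,\R}$. Their elements anticommute with $J$, and both spaces are stable under left multiplication by $J$. The claim follows if $W:=\fp_\perp V'_\R$ is zero.

Let $\alpha\in\fp_N$ and $\beta\in\fp_\perp$. Since $\beta$ commutes with $\alpha$ and with $J\alpha$, we have $J\alpha\beta=\beta J\alpha=-J\alpha\beta$. So $\alpha\beta=0$, and $\fp_N$ kills $W$. The space $W$ is stable under $J$ and $G_N(\R)$. Hence its complex structure is constant along $X_N$, and $G_N(\R)^+$ acts on it $\C$-linearly.

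Suppose that $W\neq0$. The semisimple group $G_N$ has no invariant vector in $W$, so $\dim_\C W\geqslant2$. By means of the polarization, $W$ defines a local system of holomorphic forms of rank at least $2$ on a finite cover of the smooth locus of $Z\cap Y$. Its monodromy is finite by (U). But the connected algebraic monodromy group is $G_N$, which acts non-trivially on $W$. This contradiction proves the claim.

\smallskip
\emph{Step 3: rigidity.}
Let $T'\subset X_G$ be the locus where $\varphi_*|_{V'_\R}$ is $\C$-linear. The complex structure on $V^{G_N}_\R$ is constant along $X_N$, so $T'\cap X_N=T_\varphi\cap X_N$. By Step 2 we have $T'=(T_\varphi\cap X_N)\times X_\perp$. Thus $T'$ has codimension $\dim Z$ in $X_G$ at $\tau$.

By \eqref{germ} we may identify the germ of $Y$ at $t$ with a germ in $X_G$. Let $T^\flat$ be the persistence locus of $\varphi^\flat$ in this germ. It is the preimage of the persistence locus in $Y^\flat$. By \eqref{WS}, both $\cB^\flat$ and $q\sigma$ are constant along $\wt Z$. So the fibers of the smooth map $Y_1\to Y^\flat$ have dimension at least $\dim Z$.

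If $(t^\flat,\varphi^\flat)$ were not rigid, we would have $\dim_\tau T^\flat>\dim Z$, and hence $\dim_\tau(T^\flat\cap T')>0$. On $T^\flat\cap T'$ the map $\varphi_*$ is $\C$-linear on $V'_\R$ and on $(1-e)V_\R$, and it vanishes on $V_{N,\R}$. These three spaces span $V_\R$. So $\varphi$ persists on $T^\flat\cap T'$, which contradicts the rigidity of $(t,\varphi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Fix $\gamma\leqslant g$. Consider the triples $(s,y,\varphi)$ with $(s,\varphi)$ rigid on $\cH_\gamma$, $\dim\varphi(J_s)\geqslant2$ and $\varphi(y)\in\Gamma$. By Lemma~\ref{Rigid}, it suffices to show that their values $\varphi(y)$ are controlled by the tautological section over the universal curve.

We prove by induction on $\dim Y$ that this holds for the triples with $(s,y)$ in a given closed irreducible subvariety $Y$ of the universal curve. Let $S$ be the image of $Y$ in $\cH_\gamma$. If $\dim Y>\dim S$, then $Y$ is the whole family over $S$, and the points $(s,y)$ lie in a proper closed subset by Theorem~\ref{CurveCase}. If $\dim Y=\dim S$, then the pairs are rigid on the dense open subset of $Y$ where $Y\to S$ is quasi-finite. Their values are controlled by Lemma~\ref{U} and Theorem~\ref{SectionCase}. In both cases the induction hypothesis applies to what remains.
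\end{proof}

\section{Rational curves on Kummer surfaces}\label{SecKummer}

\begin{proof}[Proof of Corollary~\ref{Kummer}]
The curve in $A$ above a non-exceptional rational curve is irreducible, because $A$ contains no rational curve. Its normalization is a double cover of $\PP^1$ with involution $-1$. So if $x\in A(\Qb)$ maps to a rational curve of type at most $g$, then either $x\in\Hyp_g(A)$ or $2x$ lies in an elliptic subgroup.

For (1), choose $x_0\in A(\Qb)$ lying in no proper algebraic subgroup, and let $\Gamma$ be the division group of $\Z x_0$. By Theorem~\ref{Main}, $x_0$ and $\Gamma\cap\Hyp_g(A)$ lie in a finitely generated group. In this group $x_0$ is divisible by only finitely many integers. So for large $n$, no solution of $nx=x_0$ maps to a rational curve of type at most $g$. These solutions are dense in $A(\C)$ as $n$ varies.

For (2), note that $A$ has no elliptic subgroup and that $\Hom(\operatorname{Jac}C_i,A)$ has rank at most $g/2$. Now apply Theorem~\ref{Main} with $\Gamma=A(K)$.
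\end{proof}

\end{document}
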